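\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cO}{{\cal O}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cE}{{\cal E}}
\newcommand{\bD}{{\bf D}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}.}

\begin{document}
\title{Multiple birational cobordisms and relations between
factorizations of birational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In this paper we construct birational cobordisms with any number of
parameters. We use them to describe the relations between
factorizations of birational maps, in characteristic zero and in all
dimensions. Two factorizations of the same map into blow-ups and
blow-downs with smooth centers differ by finitely many moves, each of
which is \'etale locally a move between toric factorizations
(Theorems 2 and 3). This follows from a statement about relations of
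all orders: the simplicial complex formed by the locally toric
families of models of a function field is contractible (Theorem 1).

W\l odarczyk [Wlo2] introduced birational cobordisms and decomposed
birational maps into locally toric steps. In the present language, he
showed that all smooth models lie in one connected component of this
complex. Together with the toric results of [Mor] and [Wlo1], this
led to the weak factorization theorem ([Wlo3], [AKMW]) and to its
functorial form [A,T]. These theorems produce factorizations but do
not compare them. For Sarkisov links, which connect Mori fiber
spaces, the relations were found in [Kal] and [BLZ]. Our tools are
the variation of quotients ([Tha], [D,H]), applied to factorization
in [H,K], and a version with several ideals of the construction
attributed to Abramovich in [Wlo2].

The main open problem of the subject is the strong factorization
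conjecture. It is known in dimension three [T,Z], and its weighted
toric form is known in all dimensions [A,P]. We do not prove any new
case of it. Nor do we reduce the toric relations to a finite list:
we show that they generate all the others.

\bigskip

Throughout, $K$ is an algebraically closed field of characteristic
zero and $F\neq K$ is a finitely generated extension of $K$. Points
of varieties are closed points.

We use canonical resolution in the following form ([B,M]; [Kol],
3.35 and 3.36; [Tem]). Let $W$ be a reduced scheme of finite type
over $K$ and $D$ an effective Cartier divisor on it. There is a
finite sequence of blow-ups $R(W,D)\to W$, with centers over
${\rm Sing}(W)\cup D$, such that $R(W,D)$ is smooth and the pullback
of $D$ has simple normal crossing support. The sequence commutes with
smooth surjective morphisms. It commutes with all smooth morphisms up
to omitting empty blow-ups. In particular a torus action preserving
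$D$ lifts to $R(W,D)$. We write $R(W)=R(W,0)$.

\head{Definition 1} A {\it model} is a normal projective variety with
an identification of its function field with $F$. Isomorphic models
are identified. We write $Y\geq X$ if the birational map from $Y$ to
$X$ is a morphism. The {\it join} $X*Y$ is the normalization of the
graph of this birational map. It is the least upper bound of $X$ and
$Y$.

A {\it divisor} is an effective Cartier divisor on some model,
identified with its pullbacks to higher models. It is {\it Cartier on}
$X$ if it is represented on $X$. A divisor $E$ {\it comes from an
ideal on} $X$ if $I\cO_Y=\cO_Y(-E)$ for an ideal $I\subset\cO_X$ and
some $Y\geq X$. In this case $X_E$ denotes the normalized blow-up of
$I$.

\bigskip

The ideal $I$ is determined by $E$ up to integral closure, and $X_E$
is the least model over $X$ on which $E$ is Cartier. For $X'\geq X$
the divisor $E$ also comes from an ideal on $X'$, and $X'_E=X'*X_E$.
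Every $Y\geq X$ has the form $X_E$. If $X$ is smooth we can divide
the ideal by its divisorial part, so that its zero set has
codimension at least two.

\head{Definition 2} A {\it chart} on a model $Z$ is a variety $V$
with \'etale morphisms $Z\leftarrow V\to X_\sigma$, where $X_\sigma$
is an affine toric variety. A model $Y\geq Z$ is {\it toric} in the
chart if
$$Y\times_ZV\simeq X_\Sigma\times_{X_\sigma}V$$
over $V$, for a subdivision $\Sigma$ of $\sigma$. A divisor is
{\it toric} in the chart if, over $V$, it agrees with the pullback of
an invariant Cartier divisor on some $X_\Sigma$.

A finite collection of models and divisors is {\it locally toric over}
$Z$ if $Z$ is covered by charts in which all its members are toric.

\bigskip

Given $v\in V$, we may shrink $V$ and replace $\sigma$ by a face so
that $v$ maps to the closed orbit. Then every nonempty closed
invariant subset of $X_\Sigma$ meets the fiber over the image of $v$.
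Hence the smoothness of $X_\Sigma$ can be checked after pullback to
$V$, and so can the property of an invariant divisor of being
effective or Cartier. We use such charts without further comment.

\head{Definition 3} Let $\bD$ be a finite set of divisors. The
simplices of the complex $\cC(\bD)$ are the finite nonempty sets $S$
of models such that $S\cup\bD$ is locally toric over some model on
which all members of $\bD$ are Cartier. We put $\cC=\cC(\emptyset)$.

\bigskip

The complex $\cC(\bD)$ is nonempty by resolution of singularities.
Our main object is $\cC$, but the proof is an induction which needs
all $\bD$.

\head{Example 1} A smooth model and its blow-up along a smooth center
form an edge of $\cC$. Now take two smooth curves in a smooth
threefold which meet only at one point, with distinct tangents.
Blowing them up in the two possible orders gives two varieties
related by a flop, and one more blow-up of each makes them equal. The
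six varieties involved lie in one simplex of $\cC$.

On the other hand, blow up a point on a smooth surface $X$ and then
three points of the exceptional curve. The exceptional locus is not a
chain, so the result is not locally toric over $X$.

\head{Remark} Cerf [Cer] compared handle decompositions by means of
families of functions. The paths in $\cC$ correspond to handle
decompositions. Actions of tori of higher rank will take the place of
families of functions.

\head{Lemma 1} {\it Consider a locally toric collection over $Z$, and
fix charts as in Definition 2.

a) The collection remains locally toric if we add joins or canonical
resolutions of its models.

b) Let $E$ be a divisor which is Cartier on a model $Y$ of the
collection. Suppose that in every chart its support lies over the
complement of the torus. Then the collection remains locally toric if
we add $E$.

c) Let $X$ be a model of the collection. The divisors and the models
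$Y\geq X$ of the collection are locally toric over $X$.}

\head{Proof} a) Both operations commute with \'etale base change and
take toric varieties to toric varieties.

b) Let $Y$ correspond to $X_\Sigma$ in a chart $V$, and let $v\in V$.
An invariant prime divisor $G\subset X_\Sigma$ is normal. It maps
properly onto a normal orbit closure in $X_\sigma$, with
geometrically integral generic fiber, so its fibers are connected.
The irreducible components of $G\times_{X_\sigma}V$ are disjoint, and
exactly one of them meets the fiber over $v$. Remove from $V$ the
images of the others, for every $G$. Then $E$ is the pullback of an
invariant divisor.

c) Use the charts $X_\tau\times_{X_\sigma}V$, where $\tau$ runs
through the cones of the fan corresponding to $X$.

\head{Definition 4} Fix $\bD$ and a total order on the set of all
divisors. An {\it $r$-cube} is a symbol
$$c=(X;E_1,\dots,E_r),\qquad E_1<\dots<E_r,$$
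where $X$ is a model on which the members of $\bD$ are Cartier, and
each $E_i$ comes from an ideal on $X$. The {\it face} $\partial_i^-c$
is obtained by omitting $E_i$. The face $\partial_i^+c$ is obtained
by omitting $E_i$ and replacing $X$ by $X_{E_i}$. The {\it corners}
of $c$ are $X$ and the joins of the models $X_{E_i}$.

The cube is {\it degenerate} if some $E_i$ is Cartier on $X$. It is
{\it locally toric} if its corners, the $E_i$ and $\bD$ are locally
toric over $X$.

\bigskip

A set $\cF$ of cubes closed under taking faces defines a CW complex
$|\cF|$, glued from geometric cubes. Note that
$\partial_i^+c=\partial_i^-c$ if $E_i$ is Cartier on $X$. For
instance, a degenerate $1$-cube is a loop.

By Lemma 1c) the locally toric cubes in $\cF$ form a subcomplex
$\cF^t$. The corners of such a cube form a simplex of $\cC(\bD)$.
Divide each geometric $r$-cube into the usual $r!$ simplices, send
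its vertices to the corresponding corners, and extend linearly. This
gives a map
$$\beta:|\cF^t|\to|\cC(\bD)|.$$
Our first task is to extend $\beta$, up to homotopy, to all of
$|\cF|$.

\bigskip

{\bf Construction of a multiple cobordism}.

\bigskip

Let $c=(X;E_1,\dots,E_r)$, and let $E_i$ come from the ideal $I_i$.
Denote by $M(c)$ the normalization of
$$M_0={\rm Spec}_X\,\cO_X[I_1t_1,t_1^{-1},\dots,I_rt_r,t_r^{-1}].$$
It does not depend on the choice of the ideals. The grading gives an
action of $T=(K^*)^r$. Let $O_i^-\subset M(c)$ be the set where
$t_i^{-1}\neq0$, and let $O_i^+$ be the complement of the zero set of
$I_it_i$. Then
$$O_i^\pm\to M(\partial_i^\pm c)\eqno(1)$$
is a principal bundle for the $i$-th factor of $T$. For $O_i^-$ this
is clear. For $O_i^+$, invert $ft_i$, where $f$ is a local section of
$I_i$. The algebra becomes a Laurent polynomial ring in $ft_i$ over
$\cO_X[I_i/f][I_jt_j,t_j^{-1}:j\neq i]$, and we normalize.

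\head{Definition 5} The {\it cobordism} of the cube $c$ is the smooth
$T$-variety $B(c)=R(M(c),D)$, where $D$ is the pullback of the sum of
the members of $\bD$. We write $\rho:B(c)\to X$ for the projection.

\head{Example 2} Let $\bD=\emptyset$ and $r=1$, and let $I_1$ define
a smooth subvariety of a smooth $X$. Then $B(c)=M(c)$ is the
deformation to the normal cone. It is a cobordism between $X$ and its
blow-up, locally of the kind described in [Wlo2], Example 1.

\bigskip

Now fix a finite set $\cF$ of cubes, closed under taking faces.
Resolve the disjoint union $W$ of all the $M(c)$, $c\in\cF$. There
are two smooth surjections $W\sqcup O_i^\pm\to W$, given on $O_i^\pm$
by the inclusion and by (1). They pull back the sequence of blow-ups
to one and the same sequence. Thus the preimage of $O_i^\pm$ in
$B(c)$ is a principal bundle over $B(\partial_i^\pm c)$, and the
exceptional divisors correspond step by step.

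Choose a positive combination $G$ of the pullbacks of these
exceptional divisors such that $L=\cO(-G)$ is very ample over $M_0$
for every cube. The sheaf $L$ is an invariant ideal, so it is
$T$-linearized. It is compatible with the principal bundles above.

For $b\in B(c)$ consider the $\chi\in{\bf Q}^r$ with the following
property: for some $n>0$ there is a homogeneous section of $L^n$ of
degree $n\chi$, defined over an affine neighborhood of $\rho(b)$ and
not vanishing at $b$. The choice of the neighborhood does not matter.
Over such a neighborhood, embed $B(c)$ in a projective space over
$M_0$ by homogeneous sections. For large $n$ the sections of $L^n$
are polynomials in these. Hence the $\chi$ in question are the
rational points of a polyhedron
$$\Pi(b)=\Delta(b)+\Gamma(b).\eqno(2)$$
Here $\Delta(b)$ is the convex hull of the degrees of the coordinates
which do not vanish at $b$. The cone $\Gamma(b)$ is generated by
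those vectors $\pm e_i$ for which $b$ lies over $O_i^\pm$. Only
finitely many polyhedra occur.

The set $B^\chi=\{b\mid\chi\in\Pi(b)\}$ is the set of semistable
points, relative to $X$, for the linearization shifted by $\chi$. It
has the good quotient
$$Q_c(\chi)=B^\chi/\!/T={\rm Proj}_X\bigoplus_n(\rho_*L^n)_{n\chi}.$$
This variety is normal and projective over $X$. It equals $X$ over
the open set where $X$ is smooth and the $I_i$ and $\bD$ are trivial.
So it is a model.

Choose an arrangement of rational hyperplanes in ${\bf R}^r$ such
that each $\Pi(b)$ is a union of its cells. Then $Q_c$ is constant on
the open cells, and thereby defined for real $\chi$. Finally choose
$N$ so that, for all cubes in $\cF$, the polytopes $\Delta(b)$ lie in
$(-N+1,N-1)^r$.

\head{Lemma 2} {\it If $\pm\chi_i\geq N-1$ then
$Q_c(\chi)=Q_{\partial_i^\pm c}(\chi')$, where $\chi'$ is obtained
from $\chi$ by omitting $\chi_i$.}

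\head{Proof} Take the sign $+$. By (2), every point of $B^\chi$ lies
over $O_i^+$. Let $b$ be any point over $O_i^+$, and let $\bar b$ be
its image in $B(\partial_i^+c)$. The cone $\Gamma(b)$ is a product of
intervals and contains $e_i$. Therefore $\chi\in\Pi(b)$ if and only
if $\chi'$ lies in the projection of $\Pi(b)$.

This projection is $\Pi(\bar b)$. Indeed, take an affine neighborhood
$X_0$ of $\rho(b)$ and $f\in I_i(X_0)$ with $ft_i$ nonzero at $b$.
Consider the affine open subset of $X_{E_i}$ over $X_0$ on which $f$
generates $I_i$. The sections of $L^n$ on $B(\partial_i^+c)$ over
this set are exactly the fractions $s/(ft_i)^k$ of degree zero in
$t_i$. Here $k\in{\bf Z}$ and $s$ is a section of $L^n$ on
$\rho^{-1}(X_0)$.

Thus $B^\chi$ is a principal $K^*$-bundle over
$B(\partial_i^+c)^{\chi'}$, and the two quotients coincide. For the
sign $-$, replace $ft_i$ by $t_i^{-1}$.

\bigskip

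The next lemma extends [Wlo2], Lemma 8, to tori of arbitrary rank.

\head{Lemma 3} {\it Let $\chi\in{\bf R}^r$. The models $Q_c(\chi')$,
for $\chi'$ in a small neighborhood of $\chi$, together with $\bD$,
are locally toric over $Q_c(\chi)$.}

\head{Proof} We may assume that $\chi$ is rational. It is enough to
take one rational $\chi'$ in each cell whose closure contains $\chi$.
Then $B^{\chi'}\subset B^\chi$, so $Q_c(\chi')\geq Q_c(\chi)$. Let
$\lambda$ be a positive multiple of $\chi'-\chi$ which is integral.

A point $z\in Q_c(\chi)$ has a neighborhood $W/\!/T$, where
$W=\{s\neq0\}$ is affine and $s$ is a section of $L^n$ of degree
$n\chi$ over an affine open subset of $X$. For $b\in W$ we have
$\chi'\in\Pi(b)$ if and only if $\chi+\varepsilon\lambda\in\Pi(b)$
for small $\varepsilon>0$. Dividing sections by powers of $s$, we see
that this holds if and only if some regular function on $W$ of degree
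$m\lambda$, $m>0$, is nonzero at $b$. Hence over $W/\!/T$
$$Q_c(\chi')={\rm Proj}\bigoplus_{m\geq0}\cO(W)_{m\lambda}.\eqno(3)$$

Let $b$ lie in the closed orbit over $z$ and let $H$ be its
stabilizer. By Luna's theorem [Lu] there is a smooth affine
$H$-invariant slice $W'\ni b$ such that $V=W'/\!/H\to W/\!/T$ is
\'etale and $T\times^HW'=W\times_{W/\!/T}V$.

The components of the pullback of $D$ are invariant, and they cut out
a simple normal crossing divisor on $W'$. Choose semi-invariant local
equations for those passing through $b$. Complete them to a
semi-invariant system of parameters at $b$. This gives an equivariant
morphism $W'\to{\bf A}^d$, with $H$ acting diagonally on ${\bf A}^d$.
By Luna's fundamental lemma we may shrink $W'$ so that
$V\to{\bf A}^d/\!/H$ is \'etale and
$W'={\bf A}^d\times_{{\bf A}^d/\!/H}V$.

Thus $V$ is a chart, and it does not depend on $\chi'$. By (3), the
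variety $Q_c(\chi')$ is, over $V$, the pullback of the toric variety
${\rm Proj}\bigoplus_m\cO({\bf A}^d)_{m\lambda|_H}$. The latter is
projective over ${\bf A}^d/\!/H$, and it is birational to it because
this is so over $V$.

A member of $\bD$ has a local equation pulled back from $X$. On $W'$
this equation is invariant, and it is a monomial times a unit at $b$.
A semi-invariant unit at a fixed point is invariant, so the monomial
is invariant too. Hence the divisor is toric after shrinking $V$.

\head{Lemma 4} {\it If $c\in\cF^t$, then the corners of $c$ and all
the models $Q_c(\chi)$ together form a simplex of $\cC(\bD)$.}

\head{Proof} Take a chart $X\leftarrow V\to X_\sigma$ in which $c$ is
toric, and choose the $I_i$ integrally closed. By flat base change
they are pulled back from monomial ideals. Hence $M(c)\times_XV$ is
the pullback of a toric variety over $X_\sigma$ whose torus contains
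$T$. By the functoriality of resolution, the same holds for
$B(c)\times_XV$. Each exceptional divisor is the pullback of an
invariant divisor, and therefore so is $G$. Again by flat base
change, $\bigoplus_n(\rho_*L^n)_{n\chi}$ is the pullback of a normal
monomial algebra. So $Q_c(\chi)$ is toric in the given chart.

\head{Proposition 1} {\it For every finite set $\cF$ of cubes closed
under taking faces, there is a continuous map
$\alpha:|\cF|\to|\cC(\bD)|$ whose restriction to $|\cF^t|$ is
homotopic to $\beta$.}

\head{Proof} Identify the geometric $r$-cubes with $[-N,N]^r$. By
Lemma 2 the functions $Q_c$ glue to a function $Q$ on $|\cF|$, and
near each face they are constant in the normal direction. So by
Lemma 3 the space $|\cF|$ has an open cover such that, on each of its
members, the values of $Q$ form a simplex of $\cC(\bD)$.

The space $|\cF|$ is compact and metrizable. Cover it by finitely
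many balls $\Omega_j$ with centers $p_j$. Take them so small that any
balls with a common point lie in one member of the first cover, and
that every closed cube meeting $\Omega_j$ contains $p_j$. For a
subordinate partition of unity $\phi_j$, put
$$\alpha(p)=\sum_j\phi_j(p)\,Q(p_j).$$
If $p$ lies in a locally toric cube, then $\alpha(p)$ and $\beta(p)$
lie in the simplex of Lemma 4. So the linear homotopy joins $\alpha$
to $\beta$ on $|\cF^t|$.

\bigskip

It remains to show that every cycle of $\cC(\bD)$ is the image of a
locally toric cycle which bounds in the complex of all cubes. The
degenerate cubes require some care, since they create homology in
that complex.

Let $A=A(\bD)$ be the chain complex generated by all cubes, with
$$\partial c=\sum_i(-1)^{i-1}(\partial_i^+c-\partial_i^-c).$$
The degenerate cubes span a subcomplex $A'$, because the two faces
which omit a Cartier divisor cancel. Put $\bar A=A/A'$. We denote by
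$A^t$, $A'^t$ and $\bar A^t$ the subcomplexes spanned by the locally
toric cubes. On oriented simplicial chains the map $\beta$ is
$$\beta(X;E_1,\dots,E_r)=\sum_{\pi}{\rm sgn}(\pi)\,
[X,\ X_{E_{\pi(1)}},\ X_{E_{\pi(1)}}*X_{E_{\pi(2)}},\ \dots],$$
where $\pi$ runs through the permutations. It vanishes on degenerate
cubes, so it induces $\bar\beta:\bar A^t\to C_*(\cC(\bD))$. We call
an augmented complex {\it acyclic} if it has the homology of a point.

\head{Lemma 5} {\it Let $\cP$ be a nonempty set of models, closed
under joins, on which the members of $\bD$ are Cartier. Let $\cE$ be
a set of divisors. Suppose that for all $X<Y$ in $\cP$ some $E\in\cE$
comes from an ideal on $X$ and has $X_E=Y$. Let
$\bar A(\cP,\cE)\subset\bar A$ be spanned by the cubes with corners
in $\cP$ and divisors in $\cE$. Then $\bar A(\cP,\cE)$ is acyclic. In
particular $\bar A$ is acyclic.}

\head{Proof} Passing to a direct limit, we may assume that $\cP$ is
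finite. Extend its order to a total order, and filter the complex
according to the model $X$ in the symbol of a cube. In the graded
piece belonging to $X$ only the faces $\partial_i^-$ survive. Up to
sign and a shift, this piece is the augmented chain complex of the
full simplex on the set of $E\in\cE$ with $X<X_E\in\cP$. It is exact
when this set is nonempty. The set is empty only for the largest
element of $\cP$, which contributes ${\bf Z}$ in degree zero.

\head{Proposition 2} {\it The map $\bar\beta$ is a chain homotopy
equivalence.}

\head{Proof} We use the acyclic carrier theorem. Suppose that each
basis element $e$ of a free augmented complex is assigned an acyclic
subcomplex of another augmented complex, containing the subcomplexes
assigned to the terms of $\partial e$. Then there is an augmentation
preserving chain map carried by this assignment, and any two such
maps are homotopic.

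{\it The carrier of a simplex.} For a simplex $S$ of $\cC(\bD)$ let
$\cP(S)$ consist of all joins of the models $R(Y)$, $Y\in S$. Let
$Y_S$ be its largest element. Let $\cE(S)$ consist of the divisors
which are Cartier on $Y_S$ and each of whose components there is
exceptional over some $R(Y)$. Both sets increase with $S$.

If $X<X'$ in $\cP(S)$, choose $Y\in S$ with $R(Y)\leq X$. Then $X'$
is the blow-up of an ideal on $R(Y)$ whose zero set has codimension
at least two. Its divisor $E$ lies in $\cE(S)$, and $X_E=X'$. So
$\bar A(S):=\bar A(\cP(S),\cE(S))$ is acyclic by Lemma 5. The
exceptional divisors of a birational toric morphism lie outside the
torus, so $\bar A(S)\subset\bar A^t$ by Lemma 1.

We obtain a chain map $\lambda:C_*(\cC(\bD))\to\bar A^t$ carried by
$S\mapsto\bar A(S)$. Both $\bar\beta\lambda$ and the identity are
carried by the simplices $S\cup\cP(S)$. Hence they are homotopic.

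{\it The carrier of a cube.} Let $c=(X;E_1,\dots,E_r)$ be locally
toric and nondegenerate. Let $U\subset X$ be the open set where $X$
is smooth and the ideals $I_i$ are trivial. Let $\cP(c)$ consist of
all joins of corners of $c$ and of their canonical resolutions. Let
$\cE(c)$ consist of the divisors which are Cartier on the largest
element of $\cP(c)$ and trivial over $U$.

Every $Y\in\cP(c)$ carries a Cartier divisor $E\in\cE(c)$ with $-E$
ample over $X$. For a corner this is a sum of some of the $E_i$. The
property is preserved by canonical resolution, whose centers do not
meet the preimage of $U$, and by joins. After replacing $E$ by a
multiple, it comes from an ideal on $X$ and $X_E=Y$. Then $Y'_E=Y$
whenever $X\leq Y'\leq Y$. So
$\bar A(c):=\bar A(\cP(c),\cE(c))$ is acyclic.

In a chart in which $c$ is toric, $X\setminus U$ lies over the
complement of the torus. Hence $\bar A(c)\subset\bar A^t$ by Lemma 1.
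All models in $\cP(c)$ coincide over $U$. It follows that $\bar A(c)$
contains $c$, the complexes $\bar A(c')$ for its nondegenerate faces
$c'$, and the complexes $\bar A(S)$ for sets $S$ of its corners. Thus
$\lambda\bar\beta$ and the identity are both carried by
$c\mapsto\bar A(c)$, and they are homotopic.

\head{Lemma 6} {\it Take the CW complex of all cubes and attach a
disc along each degenerate locally toric $1$-cube. The resulting
space is simply connected.}

\head{Proof} For $E\neq E'$ the $2$-cube determined by $X$, $E$ and
$E'$ gives the relation
$$(X;E)\,(X_E;E')=(X;E')\,(X_{E'};E)\eqno(4)$$
in the fundamental groupoid. The condition $E\neq E'$ will be no
restriction, since we may add to $E'$ a divisor which is Cartier on
$X$.

Suppose that $E$ is Cartier on $X$. Choose $E'$ so that $X_{E'}$ is
smooth and $E$ and $\bD$ together have simple normal crossing support
on it. By (4) the loop $(X;E)$ is conjugate to the locally toric loop
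$(X_{E'};E)$. So all degenerate $1$-cubes are trivial.

If $X_E\leq X_{E'}$, then (4) becomes $(X;E')=(X;E)(X_E;E')$. In the
case of equality this shows that the class of $(X;E)$ depends only on
$X$ and $Y=X_E$. Denote it by $[X,Y]$. The general case gives
$[X,Z]=[X,Y][Y,Z]$ for $X\leq Y\leq Z$.

The vertices of a closed edge path have an upper bound $Z$. Writing
each edge as $[X,Y]=[X,Z][Y,Z]^{-1}$, we see that the path is
trivial. The existence of upper bounds also gives connectedness.

\head{Definition 6} A {\it factorization} from $X$ to $X'$ is a
sequence of smooth models $X=X_0,X_1,\dots,X_m=X'$ in which, of any
two consecutive terms, one is the blow-up of the other along a smooth
center. The centers may be disconnected or empty.

A {\it locally toric move} replaces a segment of a factorization by
another factorization with the same ends. It is required that all
terms of the old and the new segment together form a simplex of
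$\cC$.

\bigskip

To pass from paths in $\cC$ to factorizations we use [A,T], Theorem
1.3.3. Let $Y$ be a smooth $K$-scheme and $I$ an ideal with nowhere
dense zero set and smooth blow-up. That theorem attaches to $(Y,I)$ a
decomposition of this blow-up into blow-ups and blow-downs with
smooth centers. Each of its terms is given as the blow-up of an ideal
on $Y$, and is isomorphic to $Y$ outside the zero set of $I$. All
these data are functorial for smooth surjective morphisms.

\head{Lemma 7} {\it Let $\cC_0\subset\cC$ be a finite subcomplex. For
each edge $e=\{Y,Y'\}$ of $\cC_0$ there is a factorization $w_e$ from
$R(Y)$ to $R(Y')$, with the following property. Every simplex $S$ of
$\cC_0$, together with the terms of all $w_e$ with $e\subset S$,
forms a simplex of $\cC$.}

\head{Proof} Put $P_e=R(R(Y)*R(Y'))$. For each vertex $Y$ of $e$
write $P_e$ as the blow-up of an ideal $I_{e,Y}$ on $R(Y)$, with zero
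set of codimension at least two.

Let $S$ be a simplex of $\cC_0$, locally toric over $Z$. By Lemma 1
we can cover $Z$ by finitely many charts $V$ in which $S$ is toric,
along with the $R(Y)$, the $P_e$ and the divisors of the $I_{e,Y}$
for $Y\in e\subset S$. Each chart gives \'etale morphisms
$$R(Y)\leftarrow W=R(Y)\times_ZV\to X_\Sigma.$$
On $W$ the ideal $I_{e,Y}$ is the pullback of a monomial ideal $J$.
The variety $X_\Sigma$ and the blow-up of $J$ are smooth.

Let ${\cal Y}$ be the disjoint union of all the pairs
$(R(Y),I_{e,Y})$ and all the pairs $(X_\Sigma,J)$ obtained in this
way. Apply the theorem of [A,T] to ${\cal Y}$. Each element of the
torus of $X_\Sigma$ gives an automorphism of ${\cal Y}$. Hence the
terms of the resulting decomposition over $X_\Sigma$ are blow-ups of
monomial ideals, and so they are toric.

The two morphisms from $W$ give two \'etale surjections
${\cal Y}\sqcup W\to{\cal Y}$. By functoriality, the decompositions
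over $R(Y)$ and over $X_\Sigma$ agree on $W$. Thus the terms over
$R(Y)$ are toric in the chart $V$. Define $w_e$ by going from $R(Y)$
to $P_e$ and then to $R(Y')$.

\head{Theorem 1} {\it For every finite set $\bD$ of divisors the
complex $\cC(\bD)$ is contractible. In particular $\cC$ is
contractible.}

\head{Proof} We first show that $\widetilde H_k(\cC(\bD))=0$ for all
$\bD$, by induction on $k$. For $k=-1$ this says that $\cC(\bD)$ is
nonempty. Let $k\geq0$. By Lemma 5 and Proposition 2, for all $\bD$
and $j$ we have
$$H_{j+1}(\bar A(\bD)/\bar A^t(\bD))\simeq
\widetilde H_j(\bar A^t(\bD))\simeq\widetilde H_j(\cC(\bD)).\eqno(5)$$

Filter $A'/A'^t$ by the number $s\geq1$ of those divisors of a cube
$(X;E_1,\dots,E_r)$ which are Cartier on $X$. The boundary does not
decrease this number, and the filtration is finite in each degree.
In a graded piece the set ${\bf E}$ of these divisors is preserved.
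Delete them from the cube and add them to $\bD$. This does not affect
the condition of being locally toric. So the $s$-th graded piece is
$$\bigoplus_{|{\bf E}|=s}
\bar A(\bD\cup{\bf E})/\bar A^t(\bD\cup{\bf E}),$$
with degrees raised by $s$. By (5), its homology in degree $k$ is the
sum of the groups $\widetilde H_{k-s-1}(\cC(\bD\cup{\bf E}))$. These
vanish by induction. Hence $H_k(A'/A'^t)=0$.

The exact sequence
$$0\to A'/A'^t\to A/A^t\to\bar A/\bar A^t\to0$$
now shows that $H_{k+1}(A/A^t)\to H_{k+1}(\bar A/\bar A^t)$ is
surjective. By (5), every class in $\widetilde H_k(\cC(\bD))$ is
therefore represented by $\beta(\partial w)$, where $w\in A_{k+1}$
and $\partial w\in A^t$. Apply Proposition 1 to the set $\cF$ of the
cubes of $w$ and their iterated faces. The cycle $\partial w$ bounds
in $|\cF|$, so
$$\beta_*[\partial w]=\alpha_*[\partial w]=0.$$
This completes the induction.

Next take a closed edge path in $\cC(\bD)$. For each of its edges
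$S=\{Y,Y'\}$, the path $R(Y),Y_S,R(Y')$ lies in the simplex
$S\cup\cP(S)$. By the proof of Proposition 2 it is the image of a
path made of locally toric $1$-cubes. So the given loop is freely
homotopic to $\beta(\gamma)$, for a closed path $\gamma$ of such
cubes.

By Lemma 6 there is a finite $\cF$ such that $\gamma$ becomes trivial
in $|\cF|$ after discs are attached along the degenerate $1$-cubes of
$\cF^t$. The map $\beta$ is constant on each of these loops. Hence
the map $\alpha$ of Proposition 1 extends over the discs. Therefore
$\alpha(\gamma)$ is null-homotopic, and so is $\beta(\gamma)$.

Thus $\cC(\bD)$ is simply connected and acyclic. By the theorems of
Hurewicz and Whitehead it is contractible.

\head{Theorem 2} {\it Let $\varphi:X\dashrightarrow X'$ be a
birational map of smooth projective varieties over an algebraically
closed field of characteristic zero. Any two factorizations of
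$\varphi$ into blow-ups and blow-downs with smooth centers, through
smooth projective varieties, are connected by a finite sequence of
locally toric moves.}

\head{Proof} Regard all the varieties as models of $F=K(X)$. The two
factorizations are edge paths in $\cC$ with the same ends. By
Theorem 1 they are connected by finitely many elementary simplicial
homotopies. Each of these changes a segment inside one simplex, and
all of them take place in a finite subcomplex $\cC_0$.

In all the paths which occur, replace each vertex $Y$ by $R(Y)$ and
each edge $e$ by the factorization $w_e$ of Lemma 7 or its reverse.
By that lemma each elementary homotopy becomes a locally toric move.
The terms of the two given factorizations are smooth, so they satisfy
$R(Y)=Y$. For them, replacing an edge $e$ by $w_e$ is itself a
locally toric move.

\bigskip

Theorem 2 reduces the question of whether a construction depends on
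the chosen factorization to the locally toric case.

\head{Theorem 3} {\it Suppose that each smooth projective variety $X$
in a birational class is assigned an object $\Phi(X)$ of some
category. Suppose that each blow-up $X'\to X$ with smooth center,
isomorphisms included, is assigned an isomorphism
$\Phi(X')\to\Phi(X)$. The following conditions are equivalent.

a) The composite of these isomorphisms and their inverses is the
identity along every factorization of an identity map whose terms
form a locally toric collection.

b) $\Phi$ extends to a functor on the groupoid of all birational maps
between these varieties.

The extension is then unique, and the group ${\rm Bir}(X)$ acts on
$\Phi(X)$.}

\head{Proof} Clearly b) implies a). Assume a). Every birational map
$\varphi$ has a factorization ([Wlo3], [AKMW]), and $\Phi(\varphi)$
must be the composite along it. Apply a) to squares formed by two
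blow-ups and two isomorphisms. This shows that the composite depends
only on the ends and on the sequence of models. Again by a), it is
unchanged by a locally toric move. By Theorem 2 it depends only on
$\varphi$. Concatenating factorizations gives
$\Phi(\psi\varphi)=\Phi(\psi)\Phi(\varphi)$.

\vspace*{1cm}

\noindent{\bf REFERENCES}

\bigskip

\noindent{\bf [AKMW]} Abramovich, D., Karu, K., Matsuki, K.,
W\l odarczyk, J. {\it Torification and factorization of birational
maps}, J. Amer. Math. Soc. 15 (2002), 531--572.

\noindent{\bf [A,T]} Abramovich, D., Temkin, M. {\it Functorial
factorization of birational maps for qe schemes in characteristic 0},
Algebra Number Theory 13 (2019), 379--424.

\noindent{\bf [A,P]} Adiprasito, K., Pak, I. {\it All triangulations
have a common stellar subdivision}, arXiv:2404.05930.

\noindent{\bf [B,M]} Bierstone, E., Milman, P. {\it Functoriality in
resolution of singularities}, Publ. Res. Inst. Math. Sci. 44 (2008),
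609--639.

\noindent{\bf [BLZ]} Blanc, J., Lamy, S., Zimmermann, S.
{\it Quotients of higher-dimensional Cremona groups}, Acta Math. 226
(2021), 211--318.

\noindent{\bf [Cer]} Cerf, J. {\it La stratification naturelle des
espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme
de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970), 5--173.

\noindent{\bf [D,H]} Dolgachev, I., Hu, Y. {\it Variation of
geometric invariant theory quotients}, Publ. Math. IH\'ES 87 (1998),
5--56.

\noindent{\bf [H,K]} Hu, Y., Keel, S. {\it A GIT proof of
W\l odarczyk's weighted factorization theorem}, preprint, 1999.

\noindent{\bf [Kal]} Kaloghiros, A.-S. {\it Relations in the Sarkisov
program}, Compositio Math. 149 (2013), 1685--1709.

\noindent{\bf [Kol]} Koll\'ar, J. {\it Lectures on resolution of
singularities}, Ann. of Math. Stud. 166, Princeton Univ. Press, 2007.

\noindent{\bf [Lu]} Luna, D. {\it Slices \'etales}, Bull. Soc. Math.
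France, M\'emoire 33 (1973), 81--105.

\noindent{\bf [Mor]} Morelli, R. {\it The birational geometry of
toric varieties}, J. Algebraic Geom. 5 (1996), 751--782.

\noindent{\bf [Tem]} Temkin, M. {\it Functorial desingularization
over ${\bf Q}$: boundaries and the embedded case}, Israel J. Math.
224 (2018), 455--504.

\noindent{\bf [Tha]} Thaddeus, M. {\it Geometric invariant theory and
flips}, J. Amer. Math. Soc. 9 (1996), 691--723.

\noindent{\bf [T,Z]} Tschinkel, Y., Zhang, Z. {\it Oda's conjecture
in dimension 3}, arXiv:2612.15257.

\noindent{\bf [Wlo1]} W\l odarczyk, J. {\it Decomposition of
birational toric maps in blow-ups and blow-downs}, Trans. Amer. Math.
Soc. 349 (1997), 373--411.

\noindent{\bf [Wlo2]} W\l odarczyk, J. {\it Birational cobordisms and
factorization of birational maps}, J. Algebraic Geom. 9 (2000),
425--449.

\noindent{\bf [Wlo3]} W\l odarczyk, J. {\it Toroidal varieties and
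the weak factorization theorem}, Invent. Math. 154 (2003), 223--331.

\end{document}
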